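\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Canonical bases attached to finite reflection groups]{Positivity of canonical bases attached to arbitrary finite reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B37, 20F55}

\keywords{Canonical basis, Reflection group, Hodge--Riemann relations, Positivity}

\begin{abstract}
To a finite real reflection group and an invariant multiset of linear forms in an open half-space, we attach a canonical basis. We prove that it is positive for the bilinear form, for induction and for restriction. The group need not be crystallographic, and the linear forms need not be the weights of a representation. Products of symmetric groups give back the canonical bases of symmetric quantum groups, so Lusztig's positivity theorem is obtained without algebraic varieties or perverse sheaves.
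\end{abstract}

\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $(I,\cdot)$ be a symmetric Cartan datum, let $\bff=\bigoplus_\nu\bff_\nu$ be the algebra of \cite[Chapter 1]{Lusztig-1993}, and let $\bB$ be its canonical basis. In \cite{Lusztig-1991}, Lusztig proved that the multiplication, the comultiplication and the bilinear form of $\bff$ have nonnegative coefficients with respect to $\bB$. His proof rests on the decomposition theorem for perverse sheaves. Kashiwara's algebraic construction \cite{Kashiwara-1991} yields the same basis but says nothing about these signs. In \cite{Varagnolo-Vasserot-2011,Rouquier-2012}, Varagnolo--Vasserot and Rouquier identified $\bB$ with the indecomposable projective modules of quiver Hecke algebras, again through perverse sheaves.

Much has since been deduced from Lusztig's theorem. In \cite{Fang-Lan-2025}, Fang--Lan used a framed Cartan datum to derive from it the positivity for tensor products of integrable highest weight modules, first obtained by categorification, see \cite{Webster-2015}. In \cite{Fang-He-2026a,Fang-He-2026b}, Fang--He enlarged the Cartan datum further and proved Lusztig's positivity conjecture for the modified quantum group. These deductions are algebraic, and their starting point is geometric.

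One may ask whether the positivity of $\bB$ itself needs geometry, and how far it extends. For Kazhdan--Lusztig bases, Elias--Williamson \cite{Elias-Williamson-2014} answered the corresponding questions: positivity holds for every Coxeter group. We prove an analogous result for canonical bases.

Let $W$ be a finite reflection group of a Euclidean space $V$, and let $N$ be a finite $W$-stable multiset of linear forms on $V$, all positive at some point. The kernels of these forms cut the dominant cone into chambers. On the $\mathbb{Q}(v)$-vector space with the chambers as a basis, consider the symmetric bilinear form
\begin{equation}\label{form}
(C,C')=(1-v^{-2})^{-\dim V}\sum_{w\in W}v^{2l(w)-d(wC,C')},
\end{equation}
where $d(wC,C')$ is the number of elements of $N$ with opposite signs on $wC$ and $C'$. Let $\bff(W,N)$ be the quotient by the radical. It has an integral form ${_{\cA}\bff}(W,N)$ over $\cA=\mathbb{Z}[v,v^{-1}]$, spanned by analogues of the monomials in divided powers, see section \ref{data}. For a dominant vector $\lambda\in V$, let $W_\lambda$ be its stabilizer and let $N_\lambda$ consist of the elements of $N$ vanishing at $\lambda$. There are explicit induction and restriction maps between $\bff(W_\lambda,N_\lambda)$ and $\bff(W,N)$, see section \ref{parabolic}.

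\begin{theorem}\label{main}
The space $\bff(W,N)$ has a bar-involution which fixes the chambers and sends $v$ to $v^{-1}$. There is a unique $\cA$-basis $\bB(W,N)$ of ${_{\cA}\bff}(W,N)$ such that\\
{\rm(a)} $\overline{b}=b$ and $(b,b')\in\delta_{b,b'}+v^{-1}\mathbb{N}[[v^{-1}]]$ for all $b,b'\in\bB(W,N)$;\\
{\rm(b)} every chamber is a linear combination of $\bB(W,N)$ whose coefficients are sums of quantum integers $[n]$ with $n\geqslant0$.\\
Moreover,\\
{\rm(c)} $\pm\bB(W,N)=\{x\in{_{\cA}\bff}(W,N)\mid \overline{x}=x,\ (x,x)\in1+v^{-1}\mathbb{Z}[[v^{-1}]]\}$;\\
{\rm(d)} for every dominant $\lambda$, the matrices of induction and restriction with respect to $\bB(W_\lambda,N_\lambda)$ and $\bB(W,N)$ have entries in $\mathbb{N}[v,v^{-1}]$.
\end{theorem}

When $W$ is a product of symmetric groups and $N$ is the multiset of weights of a space of quiver representations, $\bff(W,N)$ is $\bff_\nu$, and the theorem is Lusztig's, see section \ref{quantum}. More generally, when $W$ is the Weyl group of a reductive group and $N$ comes from a representation, the algebras used below are convolution algebras \cite{Sauter-2013,Webster-2016}, to which the decomposition theorem applies. In those cases our contribution to positivity is a proof without geometry. The theorem itself has no crystallographic, integrality or rationality hypothesis. It applies to $H_3$, $H_4$ and $I_2(m)$, and to arbitrary unions of orbits of real linear forms.

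The proof goes as follows.\\
\textbf{Step 1}. We define a graded algebra $\cH$ whose graded dimensions are given by \eqref{form}, see section \ref{algebra}.\\
\textbf{Step 2}. We frame $(W,N)$ by adding one coordinate for each orbit in $N$, and attach a finite dimensional commutative algebra $Z_C$ to each framed chamber $C$. In a range of weights, the homomorphisms between the $Z_C$ are described by the framed version of $\cH$, see Proposition \ref{structure}.\\
\textbf{Step 3}. We prove the Hodge--Riemann relations for all $Z_C$ at once, see Theorem \ref{Hodge}. This is the main step, and it occupies section \ref{HR}. A first failure would produce a linear functional which is positive on the half-sum of the positive roots and nonpositive on every inequality defining some chamber. No such functional exists.\\
\textbf{Step 4}. We deduce that $\cH$ is Morita equivalent to a positively graded algebra, see Theorem \ref{mixed}.\\
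\textbf{Step 5}. We identify ${_{\cA}\bff}(W,N)$ with the Grothendieck group of projective $\cH$-modules and prove Theorem \ref{main}, see section \ref{positivity}.

Several ingredients come from earlier work. Forms like \eqref{form} occur in Lusztig's study of graded Lie algebras \cite{Lusztig-2010}. The description of $\cH$ by paths between chambers follows Webster \cite{Webster-2016}. Step 2 is modelled on Soergel's structure theorem \cite{Soergel-1990}, and enlarging the datum is in the spirit of \cite{Fang-Lan-2025}. The use of Hodge--Riemann relations on divisors goes back to McMullen \cite{McMullen-1993} and de Cataldo--Migliorini \cite{deCataldo-Migliorini-2005}.

We use as black boxes the Hodge--Riemann relations for coinvariant algebras \cite{Elias-Williamson-2014}, and theorems on Lefschetz modules due to Kashiwara--Kawai, Cattani and Amini--Huh--Larson. They are statements about finite dimensional real vector spaces, and are recalled in section \ref{Lefschetz}. In Step 3, the walls of a chamber which are reflection hyperplanes have no adjacent chamber. The key point is that the convexity theorem of Kashiwara--Kawai supplies the inequality for these walls, see Lemma \ref{projection}.

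\section{Preliminaries}

We write $[n]=(v^n-v^{-n})/(v-v^{-1})$. Polynomial rings and their quotients are graded by the \emph{degree}, written as a superscript, with linear forms in degree $1$. We also use a second grading, called the \emph{weight}, in which linear forms have weight $2$. If $M=\bigoplus_kM_k$ is graded by weight, we put $\dim_vM=\sum_kv^{-k}\dim M_k$. For $m\in\mathbb{N}[v,v^{-1}]$, we denote by $M^{\oplus m}$ the corresponding direct sum of shifts of $M$.

\subsection{Reflection data}\label{data}

Let $V$ be a Euclidean space of dimension $r$, and let $W$ be a finite group generated by reflections of $V$. It may fix a nonzero subspace. Choose roots of length $1$ in $V^*$ and simple roots $\alpha_s$, $s\in S$. Let $V^+$ be the open cone where all $\alpha_s$ are positive; the vectors in its closure are called dominant. Let $l$ be the length function, $w_0$ the longest element and $\rho$ the half-sum of the positive roots.

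A \emph{reflection datum} $(W,N)$ consists of such a group and a finite $W$-stable multiset $N\subset V^*$ whose elements are all positive at some point of $V$. By averaging, this point can be chosen to be fixed by $W$. Hence no element of $N$ is a multiple of a root or a negative multiple of an element of $N$. We remark that any finite $W$-stable multiset of affine functions $\alpha+c$ gives a reflection datum on $V\oplus\R^2$, formed by the functions $\alpha+cx+y$, where $x,y$ are the new coordinates.

A \emph{chamber} is a connected component of $V^+\setminus\bigcup_{\alpha\in N}\ker\alpha$. For a chamber $C$ and $w\in W$, let $N_{wC}$ be the multiset of elements of $N$ which are negative on $wC$. Then $N_{wC}=wN_C$, and $C$ is determined by $N_C$.

A subset $J\subset S$ is \emph{admissible} for $C$ if $N_C$ is stable under the parabolic subgroup $W_J$. Let $w_J$ be the longest element of $W_J$, and put $[W_J]=\sum_{w\in W_J}v^{2l(w)-l(w_J)}$. The integral form ${_{\cA}\bff}(W,N)$ is the $\cA$-submodule of $\bff(W,N)$ spanned by the elements $C/[W_J]$ with $J$ admissible for $C$.

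\subsection{The algebra $\cH$}\label{algebra}

Let $R=\R[V]$. We recall some standard facts, see \cite{Hiller-1982,Rouquier-2012}. The ring $R$ is free over $R^W$, with a homogeneous basis in degrees at most $l(w_0)$. The operators $\partial_s=\alpha_s^{-1}(1-s)$ satisfy the braid relations. Their reduced products $\partial_w$ form a basis of $\End_{R^W}(R)$ as a left $R$-module, and $\partial_w$ is a nonzero rational multiple of $w$ plus a combination of shorter elements of $W$. The map $\partial_{w_0}:R\to R^W$ is a Frobenius trace.

For chambers $C,C'$, put $e_C=\prod_{\alpha\in N_C}\alpha$ and
$$\cH(C,C')=\{\phi\in\End_{R^W}(R)\mid\phi(e_CR)\subset e_{C'}R\}.$$
Composition makes $\cH=\bigoplus_{C,C'}\cH(C,C')$ an $R^W$-algebra with orthogonal idempotents $1_C$, such that $1_{C'}\cH1_C=\cH(C,C')$. An element of $\cH(C,C')$ which raises the degree by $k$ is given the weight $2k+|N_C|-|N_{C'}|$.

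There are two kinds of elementary operators. If $C$ and $C'$ are adjacent, multiplication by $\prod_{\alpha\in N_{C'}\setminus N_C}\alpha$ belongs to $\cH(C,C')$. If $\ker\alpha_s$ is a wall of $C$, then $N_C$ is stable under $s$, as one sees at a general point of that wall, and so $\partial_s\in\cH(C,C)$.

Let $C,C'$ be arbitrary and $w\in W$. Choose a segment from a point of $wC$ to a point of $C'$ which meets the reflection hyperplanes and the hyperplanes of $N$ one at a time. Replace each of its points by its dominant conjugate. We get a path from $C$ to $C'$ which crosses hyperplanes of $N$ and bounces off walls of $V^+$. Let $\tau_w\in\cH(C,C')$ be the product of the corresponding elementary operators. The bounces spell a reduced expression of $w$, and the segment crosses no hyperplane twice. By the Leibniz rule,
\begin{equation}\label{leading}
\tau_w\in\Big(\prod_{\alpha\in N_{C'}\setminus N_{wC}}\alpha\Big)\partial_w+\sum_{l(y)<l(w)}R\partial_y .
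\end{equation}
In particular, $\tau_w$ has weight $d(wC,C')-2l(w)$.

\begin{lemma}\label{basis}
Any family $(\tau_w)_{w\in W}$ in $\cH(C,C')$ which satisfies \eqref{leading} is a basis of the left $R$-module $\cH(C,C')$. Hence $\dim_v\cH(C,C')=(C,C')$.
\end{lemma}
\begin{proof}
The family is linearly independent. Let $\phi=\sum_yf_y\partial_y$ be a nonzero element of $\cH(C,C')$, and let $w$ have maximal length with $f_w\neq0$. The operator $e_{C'}^{-1}\phi e_C$ belongs to $\End_{R^W}(R)$, and its coefficient of $\partial_w$ is $f_w\,w(e_C)/e_{C'}$. So this is a polynomial. No element of $N_{C'}\setminus N_{wC}$ is proportional to an element of $N_{wC}\setminus N_{C'}$. Therefore $\prod_{\alpha\in N_{C'}\setminus N_{wC}}\alpha$ divides $f_w$. Subtract a multiple of $\tau_w$ from $\phi$ and continue.
\end{proof}

\subsection{Lefschetz modules}\label{Lefschetz}

Let $A=\bigoplus_{p\geqslant0}A^p$ be a finite dimensional commutative graded $\R$-algebra. Let $M=\bigoplus_{p\geqslant0}M^p$ be a finite dimensional graded $A$-module, with a nondegenerate $A$-invariant symmetric form $\langle\,,\rangle$ which pairs $M^p$ with $M^{d-p}$. We give $M^p$ the weight $2p-d$.

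An element $\ell\in A^1$ \emph{polarizes} $M$ if the following hold for all $p\leqslant d/2$:\\
(HL) the map $\ell^{d-2p}:M^p\to M^{d-p}$ is bijective;\\
(HR) the form $(-1)^p\langle x,\ell^{d-2p}x\rangle$ is positive definite on $M^p\cap\ker\ell^{d-2p+1}$.\\
This is an open condition, also when the module structure and the form vary continuously. A limit of polarizing elements which satisfies (HL) is polarizing. If $\ell$ and $\ell'$ polarize $M$ and $M'$, then $\ell+\ell'$ polarizes $M\otimes M'$. The connected components of the set of polarizing elements are the \emph{polarizing cones} of $M$.

\begin{theorem}\label{convex}
{\rm(a) (\cite[Proposition 1.2.2]{Kashiwara-Kawai-1987}, see also \cite[Section 2]{Amini-Huh-Larson-2025})} Every polarizing cone is convex.\\
{\rm(b) (\cite{Cattani-2008})} Let $p$ be the lowest degree of $M$, and let $\ell_1,\dots,\ell_{d-2p}$ belong to one polarizing cone. Then $(-1)^p\langle x,\ell_1\cdots\ell_{d-2p}x\rangle>0$ for all nonzero $x\in M^p$.
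\end{theorem}

For $\ell\in A^1$ and $m\geqslant0$, consider the graded $A$-module
$$J_m(M)=\ker\ell^{m+1}/(\ker\ell^m+\ell\ker\ell^{m+2}),$$
with the form induced by $\langle x,\ell^my\rangle$. The generators of the Jordan blocks of $\ell$ of size $m+1$ give a basis of it. It is functorial in $M$, and $\ell$ acts on it by zero.

\begin{theorem}[{\cite[Theorems 1.3--1.5, Corollaries 1.8, 1.11]{Amini-Huh-Larson-2025}}]\label{AHL}
Let $\cK\subset A^1$ be a nonempty open convex cone whose elements polarize $M$. Let $B\subset A$ be a subalgebra generated by elements of $\overline{\cK}$.\\
{\rm(a)} Let $X$ be an indecomposable summand of the graded $B$-module $M$, shifted so that its lowest degree is $0$, and let $d_X$ be its highest degree. Up to a scalar, $X$ has a unique nonzero $B$-invariant symmetric form which pairs $X^p$ with $X^{d_X-p}$. It is nondegenerate, and for one choice of its sign, every interior point of $\overline{\cK}\cap B^1$ in $B^1$ polarizes $X$.\\
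{\rm(b)} Give $X^p$ the weight $2p-d_X$. Then $M\cong\bigoplus_XX^{\oplus m_X}$, where each $m_X$ is a sum of quantum integers $[n]$, $n\geqslant0$.\\
{\rm(c)} If $\ell\in\overline{\cK}$, then $J_m(M)$ is polarized by every element of $\cK$, with $d-m$ in place of $d$.
\end{theorem}

Part (c) is the case $B=\R[\ell]$ of \cite[Corollary 1.11]{Amini-Huh-Larson-2025}, where $J_m(M)$ appears as the $\ell$-primitive part of the associated graded module of the perverse filtration. The next lemma is a version of \cite[Theorem 1.2]{Amini-Huh-Larson-2025} for summands of different modules.

\begin{lemma}\label{Schur}
Let $X,X'$ be indecomposable graded $B$-modules with forms as above, polarized by the same element $\kappa$. Every nonzero homomorphism $\phi:X\to X'$ of weight $k\leqslant0$ has weight $0$ and is an isomorphism.
\end{lemma}
\begin{proof}
By (HL), $\kappa$ and the weight extend to actions of $\mathfrak{sl}_2$ on $X$ and $X'$. The map $\phi$ is a highest weight vector of weight $k$ in $\Hom_\R(X,X')$. So $k=0$ and $\phi$ commutes with $\mathfrak{sl}_2$. Its adjoint $\phi^*$ is $B$-linear and also commutes with $\mathfrak{sl}_2$. There is a primitive subspace of $X$ on which $\phi$ is nonzero. By (HR), the restriction of $\phi^*\phi$ to it is nonzero and self-adjoint for a definite form. Thus $\phi^*\phi$ is not nilpotent, and so it is invertible by Fitting's lemma. Hence $\phi$ is a split injection into an indecomposable module.
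\end{proof}

\begin{theorem}[\cite{Elias-Williamson-2014}, for the Soergel module of $w_0$]\label{EW}
Let $R_W=R/(R^W_+)$ be the coinvariant algebra, with the form $\partial_{w_0}(fg)$. Every $\eta\in R_W^1$ such that $\partial_s\eta>0$ for all $s\in S$ polarizes $R_W$.
\end{theorem}

\section{Framed construction of the algebra $\cH$}

We fix a reflection datum $(W,N)$.

\subsection{Framed reflection datum}\label{framed}

Write $N=\bigsqcup_{h\in H}N^h$, where each $N^h$ is a single orbit without repetitions. Let $\tilde V=V\oplus\R^H$, with $W$-invariant coordinates $z_h$ on the second summand, and let
$$\tilde N=\{z_h+\alpha\mid h\in H,\ \alpha\in N^h\}.$$
We call $(W,\tilde N)$ the \emph{framed reflection datum}. Its linear forms are pairwise non-proportional. Put $\tilde R=\R[\tilde V]$, and let $\tilde\cH$ be the algebra of section \ref{algebra} for the framed datum. For a framed chamber $C$ we have $e_C=\prod_he_C^h$, where $e^h_C$ is the product of the factors which involve $z_h$.

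Let $U=\R[u_1,\dots,u_r]$ be a second copy of $R$, and put
$$T=U[z_h\mid h\in H],\qquad\hat R=U\otimes_{R^W}\tilde R,\qquad\hat\cH=U\otimes_{R^W}\tilde\cH .$$
Both $\hat R$ and $\hat\cH$ are free of finite rank over $T$.

\begin{definition}
Fix integers $n_1,n_2\geqslant2$. For a framed chamber $C$, we define
$$Z_C=\hat R/(z_h^{n_1}e_C^h,\ u_j^{n_2}\mid h\in H,\ 1\leqslant j\leqslant r).$$
\end{definition}

The relation $z_h^{n_1}e^h_C$ is monic in $z_h$. So $Z_C$ is obtained from $\R$ by successive Frobenius extensions. It has a trace $\int_C$, which takes the top coefficient in each $z_h$, applies $\partial_{w_0}$, and takes the top coefficient in each $u_j$. The form $\int_Cfg$ is nondegenerate. Let $d_C$ be the top degree of $Z_C$, so that $Z_C^p$ has weight $2p-d_C$. The number $d_C-|\tilde N_C|$ is independent of $C$.

If $\tilde N_{C'}=\tilde N_C\sqcup\{\beta\}$, then $Z_C$ is a quotient of $Z_{C'}$. Multiplication by $\beta$ defines a homomorphism $Z_C\to Z_{C'}$ of $\hat R$-modules, and
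\begin{equation}\label{Gysin}
\int_Cf=\int_{C'}\beta f\qquad\textrm{for all }f\in\hat R.
\end{equation}

\begin{theorem}\label{Hodge}
There is an open convex cone $\cK\subset\hat R^1$ whose elements polarize $Z_C$ for every framed chamber $C$, and whose closure contains a nonempty open subset of $T^1$.
\end{theorem}

We postpone the proof to section \ref{HR}.

\subsection{Homomorphisms between the modules $Z_C$}

\begin{lemma}\label{orbitwise}
For framed chambers $C,C'$, we have
$$\hat\cH(C,C')=\{\phi\in\End_T(\hat R)\mid\phi(e^h_C\hat R)\subset e^h_{C'}\hat R\ \textrm{for all }h\in H\}.$$
\end{lemma}
\begin{proof}
Since $U$ is free over $R^W$, it is enough to prove the corresponding statement for $\tilde\cH$ and $\tilde R$. The elementary operators satisfy the condition for each $h$, and so does $\tilde\cH(C,C')$ by Lemma \ref{basis}. The converse holds because the polynomials $e^h_{C'}$ are pairwise coprime.
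\end{proof}

We therefore have a weight preserving algebra homomorphism
$$\Psi:\hat\cH\longrightarrow E=\End_T\Big(\bigoplus_CZ_C\Big).$$

\begin{proposition}\label{structure}
Let $\mu\geqslant0$. For suitable $n_1,n_2$, the map $\Psi$ is bijective in all weights at most $\mu$.
\end{proposition}
\begin{proof}
Put $n_0=l(w_0)+|N|+(\mu+|N|)/2$. Choose $n_1>n_0$ and $n_2>n_0+n_1$.

Let $\phi:Z_C\to Z_{C'}$ be $T$-linear and homogeneous of weight at most $\mu$. It raises the degree by at most $(\mu+|N|)/2$. The $T$-module $\hat R$ has a homogeneous basis in degrees at most $l(w_0)$, and $\hat R\to Z_{C'}$ is bijective in degrees at most $n_0$. So $\phi$ has a unique homogeneous lift $\hat\phi\in\End_T(\hat R)$. It remains to show that $\hat\phi\in\hat\cH(C,C')$.

Let $g$ be an element of the basis and $h\in H$. The element $z_h^{n_1}\hat\phi(e^h_Cg)$ vanishes in $Z_{C'}$, and its degree is less than $n_2$. Hence
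$$z_h^{n_1}\hat\phi(e^h_Cg)=\sum_{k\in H}z_k^{n_1}e^k_{C'}f_k,$$
where $\hat\phi(e^h_Cg)$ and all $e^k_{C'}f_k$ have degree at most $n_0<n_1$. Regard both sides as polynomials in the variables $z_k$, and compare the monomials divisible by $z_h^{n_1}$. This gives $\hat\phi(e^h_Cg)=e^h_{C'}f_h$. Now apply Lemma \ref{orbitwise}.
\end{proof}

\subsection{Positivity of the grading}

\begin{definition}
Let $F$ be an algebra graded by weight, with orthogonal idempotents $1_C$ of weight $0$ and sum $1$. We call $F$ \emph{mixed} if there are indecomposable graded projective modules $P_b$ such that\\
{\rm(M1)} $F1_C\cong\bigoplus_bP_b^{\oplus m_{C,b}}$, where each $m_{C,b}$ is a sum of quantum integers $[n]$, $n\geqslant 0$;\\
{\rm(M2)} a nonzero homogeneous homomorphism $P_b\to P_{b'}$ has positive weight, unless $b=b'$ and it is an automorphism of weight $0$.
\end{definition}

\begin{theorem}\label{mixed}
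For every reflection datum, the algebra $\cH$ is mixed.
\end{theorem}
\begin{proof}
Put $\mu=2l(w_0)$, and choose $n_1,n_2$ as in Proposition \ref{structure}. By Lemma \ref{basis}, all weights of $\hat\cH$ are at least $-\mu$.

First, $E$ is mixed. Indeed, regard all $Z_C$ as modules over a truncation $A$ of $\hat R$ in a large degree. By Theorem \ref{Hodge}, the image $B$ of $T$ in $A$ is generated by elements of $\overline{\cK}$. By Theorem \ref{AHL}, we have $Z_C\cong\bigoplus_XX^{\oplus m_{C,X}}$. Here the $m_{C,X}$ are sums of quantum integers, and the indecomposable $T$-modules $X$ are polarized by a common element of $T^1$. This gives (M1), and Lemma \ref{Schur} gives (M2).

Next, $\hat\cH$ is mixed. As $\Psi$ is bijective in weight $0$, it matches the decompositions of $1_C$ into primitive idempotents. Suppose that the shift of $X$ by $k$ is a summand of $Z_C$. Then so is its shift by $-k$. Hence $E$, and therefore $\hat\cH$, has a nonzero element of weight $-2|k|$, so that $|k|\leqslant\mu/2$. It follows that the homomorphisms $X\to X'$ of weight at most $0$ are represented in $E$ in weights at most $\mu$. There $\Psi$ is bijective. So (M1) and (M2) pass from $E$ to $\hat\cH$.

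Finally, each chamber $C$ of $(W,N)$ lies in a unique framed chamber $\tilde C$, and $C\mapsto\tilde C$ is injective. Let $e=\sum_C1_{\tilde C}$. The algebra $e\hat\cH e$ is mixed. Setting all $z_h=0$ maps $\tilde\cH(\tilde C,\tilde C')$ to $\cH(C,C')$, and it takes a family satisfying \eqref{leading} to another one. By Lemma \ref{basis}, $\cH=e\tilde\cH e/(z_h\mid h\in H)$. Thus
$$e\hat\cH e/(T_+)\cong\cH/(R^W_+),$$
where the subscript $+$ denotes the part of positive degree.

Now let $F$ be free of finite rank over a central polynomial subalgebra generated in positive weights, and let $\bar F$ be the quotient by these generators. Idempotents of weight $0$ lift from $\bar F$ to $F$, so the indecomposable graded projective modules correspond. The homomorphism spaces over $F$ are free over the polynomial subalgebra, and reduce to those over $\bar F$. Hence $F$ is mixed if and only if $\bar F$ is. Applying this to $e\hat\cH e$ and to $\cH$ finishes the proof.
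\end{proof}

\section{The canonical basis of a reflection datum}

\subsection{Induction and restriction}\label{parabolic}

Let $\lambda\in V$ be dominant. Then $(W_\lambda,N_\lambda)$ is a reflection datum on $V$. We call its chambers \emph{local}, and denote its algebra by $\cH_\lambda$. Each local chamber contains exactly one chamber of $(W,N)$ whose closure contains $\lambda$. We identify these two chambers.

For such a chamber $C$, the polynomial $e_C$ is the product of its local version and the $W_\lambda$-invariant polynomial $\prod_{\alpha(\lambda)<0}\alpha$. So $\cH_\lambda$ is a graded subalgebra of $1_\lambda\cH1_\lambda$, where $1_\lambda=\sum_{\lambda\in\overline{C}}1_C$. The elements $\tau_y\in\cH_\lambda$, $y\in W_\lambda$, satisfy \eqref{leading} for $(W,N)$ as well. A subset $J$ which is admissible for the local chamber is admissible for $C$.

Let $W^\lambda$ be the set of elements $w$ of minimal length in $W_\lambda w$. For any chamber $C$ and $w\in W^\lambda$, the set $wC$ lies in a unique local chamber $C_w$. Induction and restriction are defined on chambers by
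\begin{equation}\label{indres}
\mathrm{ind}_\lambda(C)=C,\qquad\mathrm{res}_\lambda(C)=\sum_{w\in W^\lambda}v^{2l(w)-d(wC,C_w)}C_w .
\end{equation}
In the first formula $C$ is local. In $d(wC,C_w)$, we regard $C_w$ as a chamber of $(W,N)$. That these formulas pass to the quotients by the radicals will be part of the proof of Theorem \ref{main}.

\begin{lemma}\label{functors}
The functors $\cH1_\lambda\otimes_{\cH_\lambda}-$ and $M\mapsto1_\lambda M$ preserve finitely generated graded projective modules. On the modules $\cH_\lambda1_C$ and $\cH1_C$ respectively, they are given by \eqref{indres}.
\end{lemma}
\begin{proof}
This is clear for the first functor. For the second one, choose $\tau_w\in\cH(C,C_w)$ for each $w\in W^\lambda$. Its leading coefficient is the product of the forms which are negative at $\lambda$ and positive on $wC$. Let $C'$ be local and $y\in W_\lambda$. The leading coefficient of $\tau_y\in\cH_\lambda(C_w,C')$ is the product of the forms which vanish at $\lambda$, are negative on $C'$ and are positive on $ywC$. Since $l(yw)=l(y)+l(w)$, the product $\tau_y\tau_w$ satisfies \eqref{leading} for $yw$. By Lemma \ref{basis}, the map
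$$\bigoplus_{w\in W^\lambda}\cH_\lambda1_{C_w}\longrightarrow 1_\lambda\cH1_C,\qquad(\phi_w)\mapsto\sum_w\phi_w\tau_w,$$
is bijective. The weights of the $\tau_w$ give the stated shifts.
\end{proof}

\subsection{Positivity}\label{positivity}

Simple graded $\cH$-modules are finite dimensional. If $J$ is admissible for $C$, then $\cH(C,C)$ contains $\End_{R^{W_J}}(R)$, which is a graded matrix algebra of size $[W_J]$ over $R^{W_J}$. So for a simple graded module $L$ we have
$$\chi_L(C,J)=\dim_v(1_CL)/[W_J]\in\mathbb{N}[v,v^{-1}].$$
The argument for the next lemma imitates the Langlands classification; compare \cite{Evens-Mirkovic-1997}.

\begin{lemma}\label{independent}
Let $L$ run over the simple graded $\cH$-modules, up to isomorphism and shift. Then $\End(L)=\R$. For any homomorphism from $\cA$ to a field, the images of the functions $\chi_L$ are linearly independent.
\end{lemma}
\begin{proof}
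We argue by induction on $|N|$. If $N$ is empty, there is one chamber $C$ and $\cH=\End_{R^W}(R)$. There is one simple module, and $\chi_L(C,S)$ is a power of $v$.

Suppose that $N$ is not empty. Then $\theta=\pm\sum_{\alpha\in N}\alpha$ is a nonzero $W$-invariant linear form; its sign will be chosen later. Put
$$m(C)=\max\{\theta(x)\mid x\in\overline{C},\ |x|\leqslant1\},\qquad m(L)=\max\{m(C)\mid1_CL\neq0\}.$$
If $m(C)>0$, the first maximum is attained at a unique unit vector $\lambda(C)$.

Assume that $m=m(L)>0$, and let $e$ be the sum of the $1_C$ with $m(C)=m$. Then $eL$ is a simple $e\cH e$-module. It determines $L$ and has the same endomorphisms. Let $m(C)=m(C')=m$ and $w\in W$.\\
$\bullet$ Suppose that $w\lambda(C)\neq\lambda(C')$. The midpoint $x$ of these unit vectors satisfies $\theta(x)=m$ and $|x|<1$. Define $\tau_w$ by a segment close to the one which joins them. Then $\tau_w$ factors through a chamber $C''$ with $m(C'')>m$, and so it acts on $L$ by zero.\\
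$\bullet$ Suppose that $w\lambda(C)=\lambda(C')$. Since $\lambda(C)$ and $\lambda(C')$ are dominant, they are equal to the same vector $\lambda$, and $w\in W_\lambda$. We may then choose $\tau_w\in\cH_\lambda$.

By Lemma \ref{basis}, all chambers in the support of $eL$ have the same vector $\lambda=\lambda(L)$, and $e\cH e$ acts on $eL$ through elements of $\cH_\lambda$. A chamber whose closure contains $\lambda$ has $m(C)\geqslant m$, and equality implies $\lambda(C)=\lambda$. Hence $1_\lambda L=eL$. It is a simple $\cH_\lambda$-module with the same endomorphisms as $L$. It determines $L$ among the simple modules with the same $m$ and $\lambda$. Moreover $N_\lambda\neq N$, because $\theta(\lambda)>0$.

Chambers are open, so each $L$ has $m(L)>0$ for at least one sign of $\theta$. Thus $\End(L)=\R$ by induction.

Consider a nontrivial linear relation among the $\chi_L$. Choose the sign of $\theta$ so that the largest value $m$ of $m(L)$ in the relation is positive. Let $\lambda$ be the vector of a module attaining it. A module $L$ in the relation has $1_\lambda L\neq0$ exactly when $m(L)=m$ and $\lambda(L)=\lambda$. Restricting the relation to local chambers and their locally admissible subsets gives a nontrivial relation for $\cH_\lambda$. This contradicts the inductive hypothesis.
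\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Let $K$ be the split Grothendieck group of finitely generated graded projective $\cH$-modules, where $v^{-1}$ raises weights by $1$. It is a free $\cA$-module with basis the classes $b$ of the modules $P_b$ of Theorem \ref{mixed}. Define a bar-involution on $K$ by $\overline{b}=b$, and an $\cA$-bilinear form by $(b,b')=\dim_v\Hom(P_{b'},P_b)$. By (M2) and Lemma \ref{independent}, we have
$$(b,b')\in\delta_{b,b'}+v^{-1}\mathbb{N}[[v^{-1}]].$$
In particular the form is nondegenerate.

Send a chamber $C$ to $[\cH1_C]=\sum_bm_{C,b}\,b$. The $m_{C,b}$ are bar-invariant, so this map preserves the forms by Lemma \ref{basis}. Let $L_b$ be the simple quotient of $P_b$. Then $m_{C,b}=\dim_v1_CL_b$, and $C/[W_J]$ is sent to $\sum_b\chi_{L_b}(C,J)\,b\in K$. By Lemma \ref{independent}, these elements span $K$ modulo every maximal ideal of $\cA$. Hence they span $K$. We obtain isomorphisms
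$$\bff(W,N)\cong\mathbb{Q}(v)\otimes_\cA K,\qquad{_\cA\bff}(W,N)\cong K.$$

Let $\bB(W,N)$ be the set of the classes $b$. Then (a) holds, and (b) is (M1). The functors of Lemma \ref{functors} induce the maps \eqref{indres}, and they send projective modules to projective modules. This proves (d).

Let $x=\sum_bc_bb$ be nonzero, with $c_b\in\cA$. Let $v^k$ be the highest power of $v$ in the $c_b$, and let $a_b$ be its coefficient in $c_b$. By (a), the leading term of $(x,x)$ is $(\sum_ba_b^2)v^{2k}$. If it equals $1$ and $x$ is bar-invariant, then $x=\pm b$ for some $b$. This proves (c).

By (c), a basis satisfying (a) agrees with $\bB(W,N)$ up to signs. The signs are fixed by (b), since every $b$ occurs in some chamber.
\end{proof}

\subsection{Example}

Let $W$ be the dihedral group of order $2m$, $m\geqslant2$, acting on $\R^2\oplus\R$. Let $z$ be the last coordinate and $N=\{z-w\rho\mid w\in W\}$. Let $C_0$ and $C_1$ be the chambers with $N_{C_0}=\varnothing$ and $N_{C_1}=\{z-\rho\}$. We have $[W]=[2][m]$. The element $b_0=C_0/[W]$ has norm
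$$n=(b_0,b_0)=(1-v^{-2})^{-1}(1-v^{-4})^{-1}(1-v^{-2m})^{-1}.$$
By \eqref{form},
$$(C_1,b_0)=v^{-1}[W]\,n,\qquad(C_1,C_1)=\big(v^{-2}[W]^2+(1+v^{-2})(1-v^{-2m})\big)n.$$
So $b_1=C_1-([m]+[m-2])b_0$ satisfies
$$(b_1,b_0)=(v^{1-m}+v^{-1-m})n,\qquad(b_1,b_1)=(1+v^{-2})(1+v^{2-2m})n.$$
By Theorem \ref{main}, $b_0$ and $b_1$ belong to $\bB(W,N)$. For $m=2,3,4,6$, this is the decomposition of the cone over a flag variety under its resolution by a line bundle. The formulas hold in the same way for all other $m$.

\subsection{The case of quantum groups}\label{quantum}

Let $(I,\cdot)$ be a symmetric Cartan datum, with a total order on $I$, and let $\nu\in\mathbb{N}[I]$. Let $V$ have coordinates $x_{i,a}$, where $i\in I$ and $1\leqslant a\leqslant\nu_i$. Let $W=\prod_iS_{\nu_i}$, with simple roots $x_{i,a}-x_{i,a+1}$. Let $N$ consist of the forms $x_{i,a}-x_{j,c}$ with $i<j$, each with multiplicity $-i\cdot j$. This is a reflection datum. A word $\mathbf{i}$ of content $\nu$ determines a decreasing order of all the coordinates, and hence a chamber $C_{\mathbf{i}}$. Every chamber arises in this way.

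\begin{corollary}
There is an isomorphism $\bff_\nu\cong\bff(W,N)$ which sends $\theta_{i_1}\cdots\theta_{i_n}$ to $C_{\mathbf{i}}$, and sends Kashiwara's lower global basis to $\bB(W,N)$. The multiplication and the comultiplication of $\bff$ have structure constants in $\mathbb{N}[v,v^{-1}]$ with respect to this basis.
\end{corollary}
\begin{proof}
Consider the quiver Hecke algebra over $\R$ with $Q_{ij}(x,y)=(x-y)^{-i\cdot j}$ for $i<j$. In its faithful polynomial representation, give the variable $x_{i,a}$ to the $a$-th strand of colour $i$. A crossing of equal colours then acts by $\pm\partial_s$. Any other crossing acts by the product of the elements of $N$ which become negative. The standard basis elements satisfy \eqref{leading} up to sign. By Lemma \ref{basis}, the algebra is $\bigoplus_{\mathbf{i},\mathbf{j}}\cH(C_{\mathbf{i}},C_{\mathbf{j}})$, with the same grading. So it is graded Morita equivalent to $\cH$.

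By the theorem of Khovanov--Lauda \cite{Khovanov-Lauda-2009,Khovanov-Lauda-2011}, whose proof is algebraic, the sum over $\nu$ of the groups $K$ is the integral form of $\bff$. This identification respects the bar-involutions and the forms. The multiplication and the comultiplication come from functors which preserve projective modules. Hence the union of the bases $\bB(W,N)$ has nonnegative structure constants.

The lower global basis is integral, bar-invariant and almost orthonormal \cite{Kashiwara-1991}. By Theorem \ref{main}(c), it agrees with $\bB(W,N)$ up to signs. If $\nu\neq0$, each of its elements occurs with coefficient $1$ in some $\theta_i^{(n)}b'$, where $n\geqslant1$ and $b'$ is a global basis element \cite{Kashiwara-1991}. By induction on $\nu$ and the positivity of the multiplication, all signs are $+$.
\end{proof}

The argument of \cite{Fang-Lan-2025} takes this positivity as its input. Combined with the corollary, it proves the positivity of the canonical bases of tensor products of integrable highest weight modules without any use of perverse sheaves.

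\section{Hodge--Riemann relations}\label{HR}

It remains to prove Theorem \ref{Hodge}. In this section all chambers are framed. Since $n_1,n_2\geqslant2$, we have $Z_C^1=\hat R^1$ for every $C$.

\subsection{Quadratic extensions}

Let $Y$ be a finite dimensional commutative graded algebra with a nondegenerate trace $\int_Y$ on its top degree, and let $\Delta\in Y^2$. Put
$$Y_1=Y[y]/(y^2-\Delta),\qquad Y_2=Y_1[y']/(y'^2-\Delta).$$
Their traces are obtained by applying $\int_Y$ to the coefficients of $y$ and $yy'$ respectively.

Suppose that $\kappa$ polarizes $Y$. Then $\kappa+ay$ polarizes $Y_1$, and $\kappa+ay+a'y'$ polarizes $Y_2$, for all sufficiently small $a,a'>0$. The bound is uniform for $\kappa$ in a compact set of polarizing elements. Indeed, in terms of the generators $ay$ and $a'y'$, these algebras are small deformations of $Y[y]/(y^2)$ and $Y[y,y']/(y^2,y'^2)$. The same remark applies to the extension $Y_1\subset Y_2$.

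\begin{lemma}\label{projection}
Suppose that $\kappa_0$ polarizes $Y$. Let $\cK_1$ be the polarizing cone of $Y_1$ which contains $\kappa_0+ay$ for small $a>0$. If $\kappa\in Y^1$ and $\kappa+ay\in\overline{\cK_1}$ for some $a\in\R$, then $\kappa\in\overline{\cK_1}$.
\end{lemma}
\begin{proof}
We may assume that $\kappa+ay\in\cK_1$. Let $\cK_2$ be the polarizing cone of $Y_2$ which contains $\kappa_0+a_0y+a'_0y'$ for all small $a_0,a_0'>0$. It is stable under the involution $\sigma$ which exchanges $y$ and $y'$.

The segment from $\kappa_0+a_0y$ to $\kappa+ay$ lies in $\cK_1$. Adding $\epsilon y'$ to it, we see that $\kappa+ay+\epsilon y'\in\cK_2$ for small $\epsilon>0$. By Theorem \ref{convex}(a), the average of this element and its image under $\sigma$ lies in $\cK_2$. So $\kappa+c(y+y')$ polarizes $Y_2$ for some $c$.

The involution $\sigma$ preserves this element and the form. Therefore (HL) and (HR) hold on its $(-1)$-eigenspace, which is $Y\cdot(y-y')$. We have
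$$(y+y')(y-y')=0,\qquad\int_{Y_2}f\,(y-y')^2=-2\int_Yf\quad\textrm{for }f\in Y.$$
The minus sign is compensated by the shift of degrees by $1$. Hence $\kappa$ polarizes $Y$.

The same reasoning applies to every point of the above segment. So the whole segment from $\kappa_0$ to $\kappa$ polarizes $Y$. Adding $\epsilon y$ to it gives $\kappa+\epsilon y\in\cK_1$ for all small $\epsilon>0$.
\end{proof}

\subsection{The initial polarization}

For $s\in S$, put $\rho_s=\rho-\alpha_s/2$. It is fixed by $s$. We have $R=R^s\oplus R^s\alpha_s$. So $R_W$ is a quadratic extension of $Y_s=R^s/(R^W_+)$, with $y=\alpha_s$.

\begin{lemma}\label{singular}
The element $\rho_s$ polarizes $Y_s$.
\end{lemma}
\begin{proof}
The ring $R^s$ is generated by the $s$-invariant linear forms and the Euclidean quadratic form. So $Y_s$ is the subalgebra of $R_W$ generated by the fundamental weights $\omega_t$, $t\neq s$. These lie in the closure of the cone of Theorem \ref{EW}, and $\rho_s$ is a combination of them with positive coefficients. The $Y_s$-module $Y_s$ is an indecomposable summand of $R_W$. By Theorem \ref{AHL}(a), $\rho_s$ polarizes it, up to the sign of the trace.

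For $a>0$, the number $\partial_{w_0}((\rho_s+a\alpha_s)^{l(w_0)})$ is positive by Theorem \ref{EW}. It vanishes at $a=0$, and its derivative there is $l(w_0)\int_{Y_s}\rho_s^{l(w_0)-1}$. So the sign is correct.
\end{proof}

Similarly, if $\tilde N_C$ is stable under $s$, the defining relations of $Z_C$ lie in $U\otimes_{R^W}\tilde R^s$. Then $Z_C$ is a quadratic extension of the corresponding quotient $Y_{C,s}$ of this ring, with $y=\alpha_s$.

\begin{lemma}\label{start}
There are $\kappa\in T^1$ and polarizing cones $\cK_C$ of the algebras $Z_C$ such that\\
{\rm(a)} $\kappa+\rho\in\cK_C$ for all $C$;\\
{\rm(b)} if $\tilde N_C$ is stable under $s$, and $\kappa'+c\rho\in\overline{\cK_C}$ with $\kappa'\in T^1$ and $c\in\R$, then $\kappa'+c\rho_s\in\overline{\cK_C}$.
\end{lemma}
\begin{proof}
Let $\kappa=\epsilon^{-1}\sum_ju_j+\epsilon\sum_hz_h$ with $\epsilon>0$. In terms of $u'_j=\epsilon^{-1}u_j$ and $z'_h=\epsilon z_h$, the algebra $Z_C$ is the quotient of $R[u',z']$ by the relations
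$$f=f(\epsilon u')\ \ (f\in R^W),\qquad u_j'^{\,n_2}=0,\qquad z_h'^{\,n_1}\prod_{z_h+\alpha\in\tilde N_C}(z'_h+\epsilon\alpha)=0.$$
These define a family which is free over $\R[\epsilon]$. After multiplication by a positive constant, the trace extends to $\epsilon=0$. The fibre at $\epsilon=0$ is the tensor product of $R_W$ and truncated polynomial rings in the $u'_j$ and $z'_h$, and $\kappa=\sum_ju'_j+\sum_hz'_h$. By Theorem \ref{EW}, $\kappa+\rho$ polarizes this fibre. So it polarizes $Z_C$ for small $\epsilon$. Let $\cK_C$ be the polarizing cone which contains it.

Suppose that $\tilde N_C$ is stable under $s$. In the same way, by Lemma \ref{singular}, $\kappa+\rho_s$ polarizes $Y_{C,s}$ for small $\epsilon$. For $0\leqslant a\leqslant1/2$, consider the algebra $Y_{C,s}[y]/(y^2-a^2\alpha_s^2)$ and the element $\kappa+\rho_s+y$. At $\epsilon=0$ this element is polarizing, by Lemma \ref{singular} for $a=0$ and by Theorem \ref{EW} for $a>0$. By compactness, it is polarizing for all these $a$ when $\epsilon$ is small.

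This means that $\kappa+\rho_s+a\alpha_s$ polarizes $Z_C$ for $0<a\leqslant1/2$. For $a=1/2$ it equals $\kappa+\rho$, so all these elements lie in $\cK_C$. Now (b) follows from Lemma \ref{projection}. Since there are finitely many pairs $(C,s)$, one value of $\epsilon$ works for all of them.
\end{proof}

\subsection{Inequalities from the walls}

\begin{proof}[Proof of Theorem {\rm\ref{Hodge}}]
Let $\cK=\bigcap_C\cK_C$. It is an open convex cone by Theorem \ref{convex}(a). By Lemma \ref{start}(a), the elements $\kappa\in T^1$ with $\kappa+\rho\in\cK$ form a nonempty open set. Fix one of them. It suffices to prove that $\kappa+c\rho\in\cK$ for all $0<c\leqslant1$.

Suppose not, and let $c\in(0,1)$ be the largest exception. Put
$$\ell=\kappa+c\rho\in\overline{\cK},\qquad\xi=\kappa+\rho\in\cK.$$
Form the modules $J_m(Z_C)$ with respect to $\ell$. By Theorem \ref{AHL}(c), $J_m(Z_C)$ is polarized by every element of $\cK_C$, and its degrees are symmetric about $(d_C-m)/2$.

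If each $J_m(Z_C)$ were concentrated in its middle degree, then $\ell$ would satisfy (HL) on every $Z_C$, and so $\ell$ would belong to $\cK$. Therefore
$$j=\max\{d_C-m-2p\mid J_m(Z_C)^p\neq0\}\geqslant1,$$
where the maximum is taken over all $C$, $m$ and $p$. Choose $C,m,p$ attaining it, and an element $x\in Z_C^p\cap\ker\ell^{m+1}$ with nonzero class in $J_m(Z_C)$. Define a linear functional on $\hat R^1$ by
$$q(\gamma)=(-1)^p\int_Cx^2\,\ell^m\,\xi^{j-1}\gamma .$$
We have $q(\ell)=0$. By the maximality of $j$, the lowest degree of $J_m(Z_C)$ is $p$. So Theorem \ref{convex}(b) shows that $q$ is positive on $\cK_C$. Since $\xi-\ell=(1-c)\rho$, we obtain
\begin{equation}\label{rho}
q(\rho)>0.
\end{equation}

We claim that $q(\gamma)\leqslant0$ for every $\gamma\in\tilde V^*$ which is positive on $C$ and defines a wall of $C$. Up to a positive scalar, there are three possibilities.

$\bullet$ Suppose that $\gamma=-\beta$ with $\beta\in\tilde N_C$. The elements of $\tilde N$ are pairwise non-proportional, so the chamber $C'$ across the wall has $\tilde N_{C'}=\tilde N_C\setminus\{\beta\}$ and $d_{C'}=d_C-1$. Consider the image of $x$ in $J_m(Z_{C'})^p$. We have $d_{C'}-m-2p=j-1$, and $J_m(Z_{C'})^{p-1}=0$ by the maximality of $j$. So this image is primitive for $\xi$. By (HR) and \eqref{Gysin},
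$$0\leqslant(-1)^p\int_{C'}x^2\ell^m\xi^{j-1}=q(\beta)=-q(\gamma).$$

$\bullet$ Suppose that $\gamma\in\tilde N\setminus\tilde N_C$. The chamber $C'$ across the wall has $\tilde N_{C'}=\tilde N_C\sqcup\{\gamma\}$ and $d_{C'}=d_C+1$. Consider the class of $\gamma x$ in $J_m(Z_{C'})^{p+1}$. We have $d_{C'}-m-2(p+1)=j-1$, and $J_m(Z_{C'})^p=0$ by the maximality of $j$. So this class is primitive for $\xi$. By (HR) and \eqref{Gysin},
$$0\leqslant(-1)^{p+1}\int_{C'}\gamma^2x^2\ell^m\xi^{j-1}=-q(\gamma).$$

$\bullet$ Suppose that $\gamma=\alpha_s$. Then $\tilde N_C$ is stable under $s$. By Lemma \ref{start}(b), the element $\kappa+c\rho_s=\ell-c\alpha_s/2$ belongs to $\overline{\cK_C}$. Hence
$$0\leqslant q(\ell-c\alpha_s/2)=-c\,q(\gamma)/2 .$$

This proves the claim. The linear form $\rho$ is nonnegative on the polyhedral cone $C$. By Farkas' lemma, it is a nonnegative combination of the forms $\gamma$ which define the walls of $C$. Thus $q(\rho)\leqslant0$, which contradicts \eqref{rho}.
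\end{proof}

\end{document}
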